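\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,right=2.5cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}

\title[The Ball-Prodromou conjecture and intrinsic volumes of cube sections]{The Ball-Prodromou Conjecture via Contracting Transport and Intrinsic Volumes of Sections of the Cube}
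\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Ball and Prodromou that every $k$-dimensional central section of the cube $[-1,1]^n$ occupies at least as large a portion of each centered sphere as $[-1,1]^k$ does. Thus Vaaler's theorem holds for every rotation-invariant measure. We also show that coordinate subspaces minimize all intrinsic volumes of central sections of the cube and maximize all intrinsic volumes of projections of the cross-polytope, and we determine the equality cases. The proofs turn log-concavity and log-convexity bounds into contraction properties of transport maps. Applications to Siegel's lemma and to Voronoi cells of sphere packings are given.
\end{abstract}

\maketitle

\section{Introduction}

Estimates for sections of the cube $Q^n=[-1,1]^n$ are used in the geometry of numbers, where they give a strong form of Siegel's lemma \cite{BV}, and in convex geometry, where they were an early application of the Brascamp-Lieb inequality \cite{Ball} (see the survey \cite{NT}). The basic lower bound is the following.

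\begin{theorem}[Vaaler \cite{Vaaler}]
For every $k$-dimensional linear subspace $H\subset\R^n$, one has $\vol_k(Q^n\cap H)\ge \vol_k(Q^k)$.
\end{theorem}

Ball and Prodromou \cite{BP} conjectured that this inequality holds on each sphere separately, and proved it for $k=2$. Let $\sigma_H$ be the uniform probability measure on the unit sphere of $H$.

\begin{conjecture}[Ball-Prodromou]\label{Conj}
For every $k$-dimensional subspace $H\subset\R^n$ and every $r>0$,
$$\sigma_H\{\theta: r\theta\in Q^n\}\ge\sigma_{\R^k}\{\theta: r\theta\in Q^k\}.$$
\end{conjecture}

There are two main approaches to Vaaler's theorem and its extensions.

\medskip
The first is Vaaler's own and rests on Kanter's comparison of product measures \cite{Kanter}. It was extended to $\ell_p$-balls by Meyer and Pajor \cite{MP}. It also gives the inequality for Gaussian measures, hence for their scale mixtures, and shows by integration that coordinate subspaces maximize the mean width of projections of the cross-polytope; see Barthe, Gu\'edon, Mendelson and Naor \cite{BGMN}. It needs a product structure, which the uniform measure on a sphere lacks.

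\medskip
The second cuts the section into simplices and compares each of them with its solid angle. This is the method of Rogers \cite{Rogers} for sphere packings, and Karasev \cite{Karasev} observed that it proves Vaaler's theorem. Along these lines, Zwierzy\'nski \cite{Z} recently obtained the sharp lower bound for the surface area of sections of the cube in all dimensions. Also by means of solid angles, Ivanov \cite{Ivanov} proved that coordinate subspaces maximize the volume of projections of the cross-polytope.

\medskip
Our aim is to combine the second approach with an idea from Ammari's work on regularized Brascamp-Lieb inequalities \cite{Ammari}, which builds on \cite{Barthe,Vald}. There, log-concavity or log-convexity bounds on the inputs are converted by Caffarelli's contraction theorem \cite{Caff} into bounds on the derivatives of transport maps, and these bounds are fed into an inequality of linear algebra. We use this scheme twice. For spheres, log-concavity makes each step of a triangular transport a contraction, and the linear algebra is an entrywise inequality between Gram matrices. For intrinsic volumes, the relevant marginals are more log-convex than the Gaussian, and the linear algebra is the inequality $G^2\le G$ for principal submatrices of an orthogonal projection. Our measures live on half-lines, so we prove the contraction statements that we need instead of quoting them.

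\medskip
We now describe the results. We first show that the ratio of the volumes of $Q^n\cap H$ and $Q^k$ inside the ball of radius $r$ is non-decreasing in $r$, which settles Conjecture \ref{Conj} for all $k$ and $n$ (see Theorem \ref{Main_Sphere}). Next, we prove that the ratio of the $j$-th intrinsic volumes of these two bodies is non-decreasing in $j$, and that the corresponding ratio for projections of the cross-polytope is non-increasing (see Theorem \ref{Main_Intrinsic}). This gives sharp bounds for all intrinsic volumes. The bounds of Vaaler and Zwierzy\'nski are the cases $j=k$ and $j=k-1$ for sections, while Ivanov's bound and the mean width bound are the cases $j=k$ and $j=1$ for projections. Finally, only coordinate subspaces are extremal (see Theorem \ref{Main_Equality}).

\medskip
As far as we know, Conjecture \ref{Conj} was open for $k\ge3$, and so were the remaining cases of the bounds on intrinsic volumes. The decomposition into simplices and the entrywise inequality are due to Rogers. They compare the volume ratio at radius $r$ with its value at infinity, which does not give a lower bound at radius $r$. The new ingredients are the coupling of Proposition \ref{Coupling}, which compares any two radii, and the Gaussian inequality of Proposition \ref{Orthant}.

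\medskip
Section 2 proves the conjecture, Section 3 treats intrinsic volumes, and Section 4 identifies the optimizers. Applications are collected in Section 5, and the one-dimensional contraction theorems are proven in the appendix.

\section{Proof of the Ball-Prodromou Conjecture}

Throughout, $H$ is a subspace of $\R^n$ of dimension $k\ge1$ and $P=Q^n\cap H$. We write $|\cdot|$ for the Euclidean norm and $B$ for the closed unit ball of the space under consideration, and $\vol_0$ is the counting measure. For a convex body $L$ in a Euclidean space $E$, we set
$$s_L(r)=\sigma_E\{\theta: r\theta\in L\}.$$

\begin{theorem}\label{Main_Sphere}
The function
$$R(r)=\frac{\vol_k(P\cap rB)}{\vol_k(Q^k\cap rB)}$$
equals $1$ on $(0,1]$ and is non-decreasing on $(0,\infty)$. Moreover, for every $r>0$,
\begin{equation}\label{Sphere_Ineq}
s_P(r)\ge R(r)\,s_{Q^k}(r)\ge s_{Q^k}(r).
\end{equation}
\end{theorem}

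The proof only uses the distances from the origin to the faces of $P$. We will also need the result for each face of $P$, so we work in the following generality.

\begin{definition}
Let $d\ge1$ and $\tau=(\tau_0,\dots,\tau_d)$ with $0\le\tau_0<\tau_1<\dots<\tau_d$. A $d$-dimensional polytope $F$ in a Euclidean space is \emph{$\tau$-distant} if, for $0\le j\le d$, every point $x$ of every $(d-j)$-dimensional face of $F$ satisfies $|x|^2\ge\tau_j$.
\end{definition}

Given $\tau$, we set $c_j=\tau_j-\tau_{j-1}$ and
$$\Omega=\{t\in\R^d:1\ge t_1\ge\dots\ge t_d\ge0\},\qquad q(t)=\sum_{j=1}^dc_jt_j^2,$$
$$\Omega_u=\{t\in\Omega:q(t)<u\},\qquad A(u)=\vol_d(\Omega_u).$$
With the convention $t_0=1$ and $t_{d+1}=0$, the barycentric coordinates on the simplex $\Omega$ are
$$\lambda_j(t)=t_j-t_{j+1},\qquad 0\le j\le d.$$

\begin{theorem}\label{Monotonicity}
If $F$ is $\tau$-distant, then $r\mapsto \vol_d(F\cap rB)/A(r^2-\tau_0)$ is non-decreasing on $(\sqrt{\tau_0},\infty)$.
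\end{theorem}

The main tool is a triangular transport, in the manner of Knothe \cite{Knothe}, between the uniform measures on the sets $\Omega_u$. Its monotonicity is in the spirit of Efron's theorem \cite{Efron}.

\begin{proposition}\label{Coupling}
There are random vectors $T(u)$, $u>0$, defined on a common probability space, such that $T(u)$ is uniformly distributed on $\Omega_u$ and, for every $0\le j\le d$,
$$\Lambda_j(u):=\frac{\lambda_j(T(u))}{\sqrt{u-q(T(u))}}$$
is a non-increasing function of $u$.
\end{proposition}

\begin{proof}
\textbf{Step 1 (Log-concavity):}
For $0\le j<d$ and $b\in\R$, let
$$A_j(b)=\vol_{d-j}\Big\{1\ge t_{j+1}\ge\dots\ge t_d\ge0:\ \sum_{i>j}c_it_i^2<b\Big\},$$
and let $A_d$ be the indicator function of $(0,\infty)$. Then $A_0=A$, and each $A_j$ is bounded, non-decreasing, and positive exactly on $(0,\infty)$. Fixing $t_j=s$ and dividing the later coordinates by $s$, we find for $b>0$ and $1\le j\le d$ that
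\begin{equation}\label{Recursion_s}
A_{j-1}(b)=\int_0^1s^{d-j}A_j(bs^{-2}-c_j)\,ds.
\end{equation}
Put $\alpha_j=(d-j+1)/2$. The substitution $b=e^y$, $s=e^{(y-z)/2}$ gives
\begin{equation}\label{Recursion_z}
A_{j-1}(e^y)=\frac12e^{\alpha_jy}\int_y^\infty f_j(z)\,dz,\qquad f_j(z)=e^{-\alpha_jz}A_j(e^z-c_j).
\end{equation}
The function $f_j$ is integrable and is positive exactly on $(\log c_j,\infty)$.

We show by downward induction that $y\mapsto\log A_j(e^y)$ is concave. This is clear for $j=d$. If it holds for some $j\ge1$, we compose this non-decreasing concave function with the concave function $z\mapsto\log(e^z-c_j)$ and see that $f_j$ is log-concave. By Pr\'ekopa's theorem \cite{Prekopa}, marginals of log-concave functions are log-concave. Hence $y\mapsto\int_y^\infty f_j$ is log-concave, and \eqref{Recursion_z} gives the assertion for $j-1$. In particular, all the $f_j$ are log-concave.

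\step{Step 2 (The transport):}
Let $\omega_1,\dots,\omega_d$ be independent and uniform on $(0,1)$. For $y\in\R$, define $Z_j(y)>\max\{y,\log c_j\}$ by
$$\int_{Z_j(y)}^\infty f_j=\omega_j\int_y^\infty f_j.$$
Thus $Z_j(y)$ has density proportional to $f_j$ on $(y,\infty)$. Given $u>0$, set $b_0=u$ and, for $1\le j\le d$,
\begin{equation}\label{Chain}
y_j=\log b_{j-1},\qquad s_j=e^{(y_j-Z_j(y_j))/2}\in(0,1),\qquad b_j=e^{Z_j(y_j)}-c_j>0.
\end{equation}
We define $T=T(u)$ by $T_j=s_1\cdots s_j$, with $T_0=1$. Since $b_j=b_{j-1}s_j^{-2}-c_j$, induction gives
\begin{equation}\label{Budget}
T_j^2\,b_j=u-\sum_{i\le j}c_iT_i^2.
\end{equation}

We undo the substitution that led from \eqref{Recursion_s} to \eqref{Recursion_z}. It shows that, given $s_1,\dots,s_{j-1}$, the variable $s_j$ has density $s_j^{d-j}A_j(b_j)/A_{j-1}(b_{j-1})$ on $(0,1)$. The product of these densities telescopes. Hence $(s_1,\dots,s_d)$ has density $A(u)^{-1}\prod_js_j^{d-j}$ on the subset of $(0,1)^d$ where all the $b_j$ are positive. By \eqref{Budget}, this is the subset where $q(T)<u$. The map $s\mapsto T$ has Jacobian $\prod_js_j^{d-j}$, so $T(u)$ is uniform on $\Omega_u$.

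\step{Step 3 (The contraction):}
Fix $\omega_1,\dots,\omega_d$. By Step 1 and Lemma \ref{Contraction_Tails}, each $Z_j$ is non-decreasing and $1$-Lipschitz. In other words, both $Z_j(y)$ and $y-Z_j(y)$ are non-decreasing in $y$. By \eqref{Chain} and induction on $j$, all the $b_j$ and all the $s_j$ are non-decreasing functions of $u$. Finally, $u-q(T)=T_d^2b_d$ by \eqref{Budget}, so that
$$\Lambda_j(u)=\frac{1-s_{j+1}}{s_{j+1}\cdots s_d\,\sqrt{b_d}}\quad(0\le j<d),\qquad \Lambda_d(u)=\frac1{\sqrt{b_d}}.$$
Each of these expressions is non-increasing in $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Monotonicity}]
\textbf{Step 1 (Rogers's decomposition):}
For each face $E$ of $F$, let $a_E$ be the point of $E$ nearest to the origin. A face $E$ of positive dimension is the union of the pyramids with apex $a_E$ over its facets, and these pyramids overlap in null sets. By iteration, $F$ is, up to null sets, the disjoint union of the non-degenerate simplices
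$$S=\conv(a_0,\dots,a_d),\qquad a_j=a_{F_j},$$
where $F=F_0\supset F_1\supset\dots\supset F_d$ runs over the chains of faces with $\dim F_j=d-j$. A sum of non-decreasing functions is non-decreasing, so it suffices to prove the assertion for each $S$.

Let $i\le j$. Since $a_j\in F_i$ and $a_i$ is the nearest point of the convex set $F_i$, we have $\langle a_i,a_j-a_i\rangle\ge0$. Hence $\langle a_i,a_j\rangle\ge|a_i|^2\ge\tau_i$, that is,
$$D_{ij}:=\langle a_i,a_j\rangle-\tau_{\min\{i,j\}}\ge0\qquad\text{for all }0\le i,j\le d.$$

\step{Step 2 (Change of variables):}
The map $x(t)=\sum_j\lambda_j(t)a_j$ is an affine bijection from $\Omega$ onto $S$. As $\sum_{j\ge l}\lambda_j(t)=t_l$, we have $\sum_{i,j}\tau_{\min\{i,j\}}\lambda_i\lambda_j=\tau_0+q(t)$. Therefore
$$|x(t)|^2<\tau_0+u\quad\Longleftrightarrow\quad\sum_{i,j}D_{ij}\lambda_i(t)\lambda_j(t)<u-q(t),$$
and this condition forces $t\in\Omega_u$. Spheres meet $S$ in null sets. So, for $u=r^2-\tau_0$, Proposition \ref{Coupling} yields
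$$\frac{\vol_d(S\cap rB)}{A(u)}=\frac{\vol_d(S)}{\vol_d(\Omega)}\;\mathbb P\Big(\sum_{i,j}D_{ij}\Lambda_i(u)\Lambda_j(u)<1\Big).$$
The $D_{ij}$ are non-negative, and the $\Lambda_j$ are non-negative and non-increasing. Thus the event on the right grows with $u$.
\end{proof}

\begin{corollary}\label{Faces}
Let $0\le d\le k$, and let $F$ and $F'$ be $d$-dimensional faces of $P$ and $Q^k$ respectively. Then $|x|^2\ge k-d$ on $F$, and
$$R_F(r)=\frac{\vol_d(F\cap rB)}{\vol_d(F'\cap rB)}$$
is non-decreasing on $(\sqrt{k-d},\infty)$.
\end{corollary}

\begin{proof}
The polytope $P$ is defined in $H$ by the constraints $\pm x_i\le1$. On a face of codimension $l$, at least $l$ of them are active, and they involve distinct coordinates. So $|x|^2\ge l$ on such a face. For $d=0$, $R_F$ is the indicator function of a half-line, and we are done. For $d\ge1$, $F$ is $\tau$-distant with $\tau_j=k-d+j$. All the $c_j$ equal $1$, so the symmetries of the cube give $\vol_d(F'\cap rB)=2^dd!\,A(r^2-\tau_0)$, and Theorem \ref{Monotonicity} applies.
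\end{proof}

It remains to pass from balls to spheres.

\begin{lemma}\label{Differentiate}
Let $L,L'$ be convex bodies containing the origin in $k$-dimensional Euclidean spaces. If $R(r)=\vol_k(L\cap rB)/\vol_k(L'\cap rB)$ is non-decreasing, then $s_L(r)\ge R(r)s_{L'}(r)$ for every $r>0$.
\end{lemma}

\begin{proof}
Write $m_L(r)=\vol_k(L\cap rB)=k\vol_k(B)\int_0^rt^{k-1}s_L(t)\,dt$. Since $L$ is closed, convex and contains the origin, $s_L$ is left-continuous, and the same holds for $L'$. For $0<t<r$,
$$m_L(r)-m_L(t)=R(r)m_{L'}(r)-R(t)m_{L'}(t)\ge R(r)\big(m_{L'}(r)-m_{L'}(t)\big).$$
Divide by $r-t$ and let $t\uparrow r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main_Sphere}]
Both $P$ and $Q^k$ contain the unit ball, so $R=1$ on $(0,1]$. The monotonicity is Corollary \ref{Faces} with $d=k$, and \eqref{Sphere_Ineq} follows from Lemma \ref{Differentiate}.
\end{proof}

\section{Intrinsic Volumes of Sections and Projections}

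Let $\Diamond^n=\conv(\pm e_1,\dots,\pm e_n)$ be the cross-polytope, and let $v_i$ be the orthogonal projection of $e_i$ onto $H$. The projection of $\Diamond^n$ onto $H$ is $K=\conv(\pm v_1,\dots,\pm v_n)$. It is the polar body in $H$ of
$$P=\{x\in H:|\langle v_i,x\rangle|\le1\text{ for all }i\}.$$

For a face $F$ of a $k$-dimensional polytope $L\subset H$, we denote by $N_F$ its cone of outer normals, and by $\gamma$ the standard Gaussian measure on the linear span of $N_F$. The intrinsic volumes of $L$ are given by (see \cite[Section 4.2]{Schneider})
\begin{equation}\label{Def_Vj}
V_j(L)=\sum_{\dim F=j}\vol_j(F)\,\gamma(N_F),\qquad0\le j\le k.
\end{equation}
Thus $V_0=1$, $V_1$ is proportional to the mean width, $2V_{k-1}$ is the surface area and $V_k$ is the volume.

\begin{theorem}\label{Main_Intrinsic}
For every $k$-dimensional subspace $H\subset\R^n$,
\begin{equation}\label{Chain_P}
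1\le\frac{V_1(P)}{V_1(Q^k)}\le\frac{V_2(P)}{V_2(Q^k)}\le\dots\le\frac{V_k(P)}{V_k(Q^k)}.
\end{equation}
Dually,
\begin{equation}\label{Chain_K}
1\ge\frac{V_1(K)}{V_1(\Diamond^k)}\ge\frac{V_2(K)}{V_2(\Diamond^k)}\ge\dots\ge\frac{V_k(K)}{V_k(\Diamond^k)}.
\end{equation}
In particular, $V_j(P)\ge2^j\binom kj$ and $V_j(K)\le V_j(\Diamond^k)$ for all $1\le j\le k$.
\end{theorem}

\subsection{Reduction to a single normal cone}

Let $h_L$ be the support function of $L$, and set
$$\bar h(L,F)=\frac1{\gamma(N_F)}\int_{N_F}h_L\,d\gamma.$$
The next lemma is a form of the classical expression of mixed volumes through area measures.

\begin{lemma}\label{Minkowski}
For $0\le j\le k-1$,
$$(j+1)V_{j+1}(L)=\sqrt{2\pi}\sum_{\dim F=j}\vol_j(F)\,\gamma(N_F)\,\bar h(L,F).$$
\end{lemma}

\begin{proof}
Choose a point $z_F$ in each $j$-dimensional face $F$. If $F$ is a facet of a face $E$, let $\nu_{E,F}$ be the outer unit normal of $E$ along $F$, parallel to $E$. The divergence theorem in $E$ gives
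$$(j+1)\vol_{j+1}(E)=\sum_{F\subset E}\vol_j(F)\langle z_F,\nu_{E,F}\rangle.$$
For fixed $F$, the facets of the cone $N_F$ are the cones $N_E$, and their inner unit normals are the $\nu_{E,F}$. The divergence theorem for the Gaussian density on $N_F$ gives
$$\sqrt{2\pi}\int_{N_F}y\,d\gamma(y)=\sum_{E\supset F}\gamma(N_E)\,\nu_{E,F}.$$
Multiply the first identity by $\gamma(N_E)$ and sum over $E$. Then use the second identity and the fact that $h_L(y)=\langle z_F,y\rangle$ on $N_F$.
\end{proof}

By \eqref{Def_Vj}, the quotient $V_{j+1}(L)/V_j(L)$ is therefore $\sqrt{2\pi}/(j+1)$ times a weighted average of the numbers $\bar h(L,F)$ with $\dim F=j$. For $Q^k$ and for $\Diamond^k$, these numbers depend only on $j$. It is thus enough to compare $\bar h$ face by face.

\subsection{Sections of the cube}

We set $\beta=\sqrt{2/\pi}$, which is the mean of the absolute value of a standard Gaussian variable.

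\begin{proposition}\label{Orthant}
Let $G$ be a symmetric $l\times l$ matrix with $0<G\le I$, and let $Y$ have density proportional to $e^{-\langle Gy,y\rangle/2}$ on $[0,\infty)^l$. Then
$$\sum_{i=1}^l\E Y_i\ge l\beta,$$
with equality if and only if $G=I$.
\end{proposition}

\begin{proof}
Let $f_i$ be the density of $Y_i$. It is smooth and positive on $[0,\infty)$ and tends to $0$ at infinity. Put $m_i=\E Y_i$, $\rho_i=f_i(0)$ and $z_i=m_i-\rho_i$.

\step{Step 1 (Linear algebra):}
Integrating $\partial_ie^{-\langle Gy,y\rangle/2}$ over the orthant gives $\rho=Gm$. Since $G^2\le G$,
\begin{equation}\label{Linear_Algebra}
\sum_{i=1}^l\rho_iz_i=\langle(G-G^2)m,m\rangle\ge0.
\end{equation}

\step{Step 2 (The contraction):}
As $G_{ii}\le1$, the function $e^{y_i^2/2-\langle Gy,y\rangle/2}$ is log-convex in $y_i$. By H\"older's inequality, integration in the other variables preserves this property. So $f_i$ is more log-convex than the standard Gaussian density, that is, $(\log f_i)''\ge-1$.

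Let $M=\varphi/\Phi$, where $\varphi$ and $\Phi$ are the standard Gaussian density and distribution function. The function $M$ maps $\R$ onto $(0,\infty)$, so we may choose $\zeta_i$ with $M(\zeta_i)=\rho_i$. Lemma \ref{Contraction_HalfLine} gives $z_i\ge\zeta_i$, and Lemma \ref{Tangent} then gives
\begin{equation}\label{Rho_Bound}
\rho_i\ge\beta-\beta^2\zeta_i\ge\beta-\beta^2z_i,\qquad\text{hence}\qquad m_i-\beta\ge(1-\beta^2)z_i.
\end{equation}
In addition, $t\mapsto\mathbb P(Y_i>t)$ is log-concave by Pr\'ekopa's theorem, so it is at most $e^{-\rho_it}$ for $t\ge0$. Integrating, we get
\begin{equation}\label{Rho_m}
\rho_im_i\le1.
\end{equation}

\step{Step 3 (Conclusion):}
Set $\kappa=(1-\beta^2)/\beta\in(0,1)$. We claim that, for each $i$,
\begin{equation}\label{Pointwise}
m_i-\beta\ge\kappa\rho_iz_i.
\end{equation}
If $z_i(\rho_i-\beta)\le0$, then $\kappa\rho_iz_i\le\kappa\beta z_i=(1-\beta^2)z_i$, and \eqref{Rho_Bound} applies. The case $z_i<0$, $\rho_i<\beta$ is excluded by \eqref{Rho_Bound}. In the remaining case, $z_i>0$ and $\rho_i>\beta$. Then $\rho_i^2<\rho_im_i\le1$ by \eqref{Rho_m}, so $m_i-\beta>z_i>\kappa\rho_iz_i$. This proves \eqref{Pointwise}. Summing over $i$ and using \eqref{Linear_Algebra}, we obtain the inequality.

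Suppose that equality holds. Then \eqref{Pointwise} is an equality for every $i$. So we are in the first case, and all inequalities in \eqref{Rho_Bound} are equalities. By the equality cases of Lemmas \ref{Contraction_HalfLine} and \ref{Tangent}, $z_i=\zeta_i=0$ and $f_i=2\varphi$. Thus $\E|Y|^2=l$. Polar coordinates show that $\langle GY,Y\rangle$ has the $\chi^2$ distribution with $l$ degrees of freedom. Hence $\E\langle(I-G)Y,Y\rangle=0$, which forces $G=I$. The converse is clear.
\end{proof}

\begin{proof}[Proof of \eqref{Chain_P}]
Let $F$ be a face of $P$ of codimension $l\ge1$. The cone $N_F$ is generated by the vectors $w\in\{\pm v_i\}$ such that $\langle w,\cdot\rangle=1$ on $F$. Triangulate it into $l$-dimensional simplicial cones generated by such vectors, and consider one of these cones, with generators $w_1,\dots,w_l$.

The matrix $(\langle v_i,v_j\rangle)_{i,j\le n}$ is that of the orthogonal projection onto $H$. Up to conjugation by a diagonal matrix of signs, the Gram matrix $G$ of $w_1,\dots,w_l$ is a principal submatrix of it. Therefore $0<G\le I$. In the coordinates $y\mapsto\sum y_iw_i$, the Gaussian density on the cone is proportional to $e^{-\langle Gy,y\rangle/2}$, and $h_P=\sum y_i$. By Proposition \ref{Orthant}, the Gaussian average of $h_P$ over each simplicial cone is at least $l\beta$. Hence
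$$\bar h(P,F)\ge l\beta.$$
For the faces of $Q^k$, we have $G=I$ and equality holds. Lemma \ref{Minkowski} now gives $V_{j+1}(P)/V_j(P)\ge V_{j+1}(Q^k)/V_j(Q^k)$ for $0\le j\le k-1$. As $V_0=1$, this is \eqref{Chain_P}.
\end{proof}

\subsection{Projections of the cross-polytope}

\begin{proof}[Proof of \eqref{Chain_K}]
Let $E$ be a face of $K$ of dimension $j\le k-1$, and let $F$ be the dual face of $P$, which has dimension $d=k-1-j$. Then
$$N_E=\{sx:s\ge0,\ x\in F\},\qquad h_K(sx)=s.$$
In these coordinates, the Lebesgue measure on $N_E$ is a constant multiple of $s^d\,ds\,d\vol_d(x)$. Integrating in $s$, we get
$$\bar h(K,E)=C_d\,\frac{J_{d+2}(F)}{J_{d+1}(F)},\qquad J_p(F)=\int_F|x|^{-p}\,d\vol_d(x),$$
where $C_d>0$ depends only on $d$. Since $|x|^2\ge k-d$ on $F$,
$$J_p(F)=p\int_{\sqrt{k-d}}^\infty r^{-p-1}\vol_d(F\cap rB)\,dr.$$

Take $F'$ and $R_F$ as in Corollary \ref{Faces}, and let $\nu$ be the probability measure on $(\sqrt{k-d},\infty)$ with density proportional to $r^{-d-2}\vol_d(F'\cap rB)$. The function $R_F$ is bounded and non-decreasing, while $1/r$ is decreasing. By Chebyshev's integral inequality,
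$$\frac{J_{d+2}(F)}{J_{d+1}(F)}=\frac{d+2}{d+1}\cdot\frac{\int r^{-1}R_F\,d\nu}{\int R_F\,d\nu}\le\frac{d+2}{d+1}\int r^{-1}\,d\nu=\frac{J_{d+2}(F')}{J_{d+1}(F')}.$$
Thus $\bar h(K,E)\le\bar h(\Diamond^k,E')$, where $E'$ is the face of $\Diamond^k$ dual to $F'$. Lemma \ref{Minkowski} gives $V_{j+1}(K)/V_j(K)\le V_{j+1}(\Diamond^k)/V_j(\Diamond^k)$ for $0\le j\le k-1$, which is \eqref{Chain_K}.
\end{proof}

\section{Optimizers}

We call $H$ a coordinate subspace if it is spanned by $k$ of the vectors $e_i$. In that case $P$ and $K$ are isometric to $Q^k$ and $\Diamond^k$. The function $s_{Q^k}$ takes values strictly between $0$ and $1$ exactly on $(1,\sqrt k)$, so this is the relevant range for Conjecture \ref{Conj}.

\begin{theorem}\label{Main_Equality}
Each of the following conditions implies that $H$ is a coordinate subspace:
\begin{itemize}
\item[(i)] $\vol_k(P\cap rB)=\vol_k(Q^k\cap rB)$ for some $r>1$,
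\item[(ii)] $s_P(r)=s_{Q^k}(r)$ for some $1<r<\sqrt k$,
\item[(iii)] $V_j(P)=V_j(Q^k)$ for some $1\le j\le k$,
\item[(iv)] $V_j(K)=V_j(\Diamond^k)$ for some $1\le j\le k$.
\end{itemize}
\end{theorem}

\begin{proof}
Note that $|v_i|\le1$, with equality if and only if $e_i\in H$. Let $N$ be the number of indices with $|v_i|=1$. We have to show that $N=k$.

\medskip
Assume (i). By Theorem \ref{Main_Sphere}, $R=1$ on $(0,r]$. For $t>1$ close to $1$, the set $(tB\cap H)\setminus P$ consists of $2N$ disjoint caps of height $t-1$, while $tB\setminus Q^k$ consists of $2k$ such caps. Hence $N=k$.

\medskip
Assume (ii). As $s_{Q^k}(r)>0$, \eqref{Sphere_Ineq} gives $R(r)=1$, which is (i).

\medskip
Assume (iii). By \eqref{Chain_P}, $V_1(P)=V_1(Q^k)$. So equality holds in Proposition \ref{Orthant} for each simplicial cone used at a vertex of $P$. The $k$ generators of such a cone are therefore orthonormal, and $N=k$.

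\medskip
Assume (iv). By \eqref{Chain_K}, $V_1(K)=V_1(\Diamond^k)$. Since $h_K$ is the gauge of $P$, the number $V_1(K)$ equals a constant depending only on $k$ times
$$\int h_K\,d\sigma_H=\int_0^\infty\big(1-s_P(1/t)\big)\,dt.$$
The same formula holds for $\Diamond^k$ and $Q^k$. By \eqref{Sphere_Ineq}, $s_P=s_{Q^k}$ almost everywhere, and (i) follows by integration in polar coordinates.
\end{proof}

\begin{example}
A later step of a chain may be an equality for a non-coordinate subspace. For $H=(1,1,1)^\perp\subset\R^3$, the bodies $P$ and $K$ are regular hexagons with sides $\sqrt2$ and $\sqrt{2/3}$. The chains \eqref{Chain_P} and \eqref{Chain_K} read
$$1<\frac{3\sqrt2}4<\frac{3\sqrt3}4\qquad\text{and}\qquad1>\frac{\sqrt3}2=\frac{\sqrt3}2.$$
\end{example}

\section{Some Applications}

A rotation-invariant measure on $\R^k$ can be carried to $H$ by any linear isometry. Integrating \eqref{Sphere_Ineq} over the radius, and inserting Theorem \ref{Main_Intrinsic} into Steiner's formula, we obtain the following.

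\begin{corollary}
For every rotation-invariant Radon measure $\mu$ on $\R^k$, one has $\mu(P)\ge\mu(Q^k)$. Moreover, for every $t\ge0$ and with $B$ the $k$-dimensional unit ball,
$$\vol_k(P+tB)\ge\vol_k(Q^k+tB),\qquad\vol_k(K+tB)\le\vol_k(\Diamond^k+tB).$$
\end{corollary}

The argument of Bombieri and Vaaler \cite{BV} now gives a version of Siegel's lemma that controls two norms of the same solution.

\begin{corollary}
Let $W$ be an $m\times n$ integer matrix of rank $m<n$, and let $k=n-m$. If $a,b>0$ satisfy
$$\vol_k(aQ^k\cap bB)\ge2^k\sqrt{\det(WW^T)},$$
then there is a non-zero $x\in\mathbb Z^n$ with $Wx=0$, $\max_i|x_i|\le a$ and $|x|\le b$.
\end{corollary}

\begin{proof}
Let $H=\ker W$. The lattice $H\cap\mathbb Z^n$ has covolume at most $\sqrt{\det(WW^T)}$ (see \cite{BV}). By Theorem \ref{Main_Sphere}, $\vol_k(aP\cap bB)\ge\vol_k(aQ^k\cap bB)$. Minkowski's convex body theorem applied to $aP\cap bB$ gives the claim.
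\end{proof}

Finally, Theorem \ref{Monotonicity} shows that Rogers's bound for sphere packings holds sphere by sphere. Let $\Delta\subset\R^k$ be a regular simplex of edge length $2$ with a vertex at the origin, and let $\omega$ be its normalized solid angle at that vertex. Let $D$ be the set of points of $\Delta$ that are at least as close to the origin as to any other vertex.

\begin{theorem}\label{Packing}
Let $X\subset\R^k$ contain the origin and have mutual distances at least $2$, and let $C$ be the Voronoi cell of the origin. Then $\mu(C)\ge\mu(D)/\omega$ for every rotation-invariant Radon measure $\mu$ with $\mu(\{0\})=0$.
\end{theorem}

\begin{proof}
Let $\tau_j=2j/(j+1)$ for $0\le j\le k$, and $L=C\cap2Q^k$. We check, following Rogers, that the polytope $L$ is $\tau$-distant. Let $x$ lie in a face of codimension $j$. If $x$ is on the boundary of $2Q^k$, then $|x|^2\ge4$. Otherwise $x$ is at distance $|x|$ from $j+1$ points $x_0,\dots,x_j$ of $X$, and
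$$4\binom{j+1}2\le\sum_{i<i'}|x_i-x_{i'}|^2\le(j+1)\sum_i|x_i-x|^2=(j+1)^2|x|^2.$$

The barycentric subdivision of $\Delta$ splits $D$ into $k!$ simplices. The vertices $a_0=0,a_1,\dots,a_k$ of each of them satisfy $\langle a_i,a_j\rangle=\tau_{\min\{i,j\}}$. Hence $\vol_k(D\cap rB)$ is a constant multiple of $A(r^2)$. By Theorem \ref{Monotonicity}, $\vol_k(L\cap rB)/\vol_k(D\cap rB)$ is non-decreasing, and it equals $1/\omega$ for small $r$. Lemma \ref{Differentiate} gives $s_L\ge s_D/\omega$, and we integrate over the radius.
\end{proof}

For the Lebesgue measure, Theorem \ref{Packing} is Rogers's bound \cite{Rogers}. When $\mu$ is the law of a rotation-invariant noise with a density, it bounds from below the probability of correct nearest-neighbour decoding in terms of the minimum distance alone. Equality holds for the hexagonal lattice in the plane.

\appendix

\section{One-dimensional Contraction Theorems}

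The first two lemmas are elementary counterparts, for measures on half-lines, of Caffarelli's theorem \cite{Caff}. The first concerns the monotone transport between two tails of a log-concave function.

\begin{lemma}\label{Contraction_Tails}
Let $f$ be an integrable log-concave function on $\R$ that is positive exactly on a half-line $(\alpha,\infty)$, and let $0<\omega<1$. For $y\in\R$, define $Z(y)$ by $\int_{Z(y)}^\infty f=\omega\int_y^\infty f$. Then
$$0\le Z(y+h)-Z(y)\le h\qquad\text{for all }y\in\R,\ h\ge0.$$
\end{lemma}

\begin{proof}
The function $\Psi(y)=-\log\int_y^\infty f$ is convex by Pr\'ekopa's theorem. It is constant on $(-\infty,\alpha]$ and increases strictly to $+\infty$ on $[\alpha,\infty)$. So $Z(y)$ is the unique solution of $\Psi(Z(y))=\Psi(y)-\log\omega$. It exceeds $\max\{y,\alpha\}$ and is non-decreasing in $y$. By convexity,
$$\Psi(Z(y)+h)\ge\Psi(Z(y))+\Psi(y+h)-\Psi(y)=\Psi(Z(y+h)),$$
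whence $Z(y+h)\le Z(y)+h$.
\end{proof}

Recall that $M=\varphi/\Phi$. For $\zeta\in\R$, the function $g_\zeta(t)=\varphi(t-\zeta)/\Phi(\zeta)$ is a probability density on $[0,\infty)$, with $g_\zeta(0)=M(\zeta)$ and mean $\zeta+M(\zeta)$.

\begin{lemma}\label{Contraction_HalfLine}
Let $f$ be a positive $C^2$ probability density on $[0,\infty)$ that tends to $0$ at infinity and satisfies $(\log f)''\ge-1$ and $f(0)=M(\zeta)$. Then the increasing map $T$ that pushes $f$ forward to $g_\zeta$ is $1$-Lipschitz. Consequently,
$$\int_0^\infty tf(t)\,dt\ge\zeta+f(0),$$
with equality only if $f=g_\zeta$.
\end{lemma}

\begin{proof}
We use the maximum principle. Define $U$ on $[0,1]$ by $U\big(\int_0^tf\big)=f(t)$ and $U(1)=0$, and define $W$ in the same way from $g_\zeta$. Both functions are continuous on $[0,1]$, positive and $C^2$ on $(0,1)$, and they agree at $0$ and at $1$. Differentiating twice, we find
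$$UU''=(\log f)''(t)\ge-1,\qquad WW''=-1.$$
If $U-W$ had a positive maximum, it would be attained in $(0,1)$. At that point $(U-W)''\ge1/W-1/U>0$, which is impossible. Hence $U\le W$ and
$$T'(t)=\frac{f(t)}{g_\zeta(T(t))}=\frac UW\Big(\int_0^tf\Big)\le1.$$
As $T(0)=0$, we get $T(t)\le t$. Integrating against $f$ gives the inequality, and equality forces $T$ to be the identity.
\end{proof}

The last lemma follows from the convexity of $M$, due to Sampford \cite{Sampford}. We include a direct proof. Recall that $\beta=\sqrt{2/\pi}=M(0)$.

\begin{lemma}\label{Tangent}
For every $\zeta\in\R$, one has $M(\zeta)\ge\beta-\beta^2\zeta$, with equality only at $\zeta=0$.
\end{lemma}

\begin{proof}
Put $\ell(\zeta)=\beta-\beta^2\zeta$. The assertion is clear for $\zeta\ge1/\beta$, where $\ell\le0$. On $(-\infty,1/\beta)$, let $\psi=\varphi/\ell-\Phi$. Then $\psi(-\infty)=\psi(0)=0$ and
$$\psi'(\zeta)=\frac{\varphi(\zeta)}{\ell(\zeta)^2}\big(\beta^2-\zeta\ell(\zeta)-\ell(\zeta)^2\big)=\frac{\beta\varphi(\zeta)}{\ell(\zeta)^2}\,\zeta\,\big(2\beta^2-1+\beta(1-\beta^2)\zeta\big).$$
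Since $1/2<\beta^2<1$, the last factor is increasing and vanishes at some $\zeta_1<0$. So $\psi$ increases strictly on $(-\infty,\zeta_1)$, decreases strictly on $(\zeta_1,0)$ and increases strictly on $(0,1/\beta)$. Therefore $\psi>0$ away from $0$.
\end{proof}

\end{document}
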